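\documentclass[10pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\alf}{\mathscr{A}}
\newcommand{\FS}{\alf^{\Z}}
\newcommand{\Sg}{\mathbb{S}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{{\bar d}}
\DeclareMathOperator{\Ber}{Ber}

\title[On Markov approximations and Gibbs measures]{On Markov approximations, Gibbs measures and Kolmogorov automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify, up to isomorphism, the stationary processes over a finite alphabet $\alf$ that are determined by continuous positive conditional probabilities. Every ergodic automorphism with entropy strictly between $0$ and $\log|\alf|$ has a model on $\FS$ which is both the unique $g$-measure of a continuous positive function $g$ and the unique invariant Gibbs measure of a continuous positive specification. Uniqueness among all measures, invariant or not, can be achieved exactly for Kolmogorov automorphisms. It follows that every Kolmogorov automorphism of finite entropy has a finite generator with trivial two-sided tail. It also follows that every ergodic automorphism of finite positive entropy is isomorphic to a uniform martingale over a finite alphabet, and is the natural extension of an absolutely continuous invariant measure of a $C^1$ expanding circle map.
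\end{abstract}
\maketitle

A shift invariant measure $\mu$ on $\FS$ comes with a sequence of Markov approximations, the $n$-th of which has transition probabilities $\mu(x_0\mid x_{-n}\ldots x_{-1})$. These chains always tend to $\mu$ in the weak$^*$ topology and in entropy, so only a stronger mode of convergence can say something about $\mu$. By a theorem of Friedman and Ornstein \cite{FO70}, convergence in the $\dbar$ metric singles out the Bernoulli processes among the totally ergodic ones. Konieczny, Kupsa and Kwietniak \cite{KKK} took this theorem as the model for their theory of $\dbar$-approachable shift spaces, and that work is our starting point.

We consider the other classical mode of convergence, in which the transition probabilities converge uniformly to a positive limit $g$. Then $\mu$ is a \emph{$g$-measure} in the sense of Keane \cite{Keane}, and a \emph{uniform martingale} in the sense of Kalikow \cite{Kal90}. If the same holds when one conditions on both sides of $x_0$, then $\mu$ is a \emph{Gibbs measure} for a continuous specification. In either case the best possible situation is that the limiting conditional probabilities determine $\mu$, so that there is no phase transition. We ask which measure preserving systems arise in this way.

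Our main result, Theorem \ref{thm:main}, gives a complete answer. If uniqueness is required among invariant measures, then the only restrictions are ergodicity and the obvious bounds on entropy. If uniqueness is required among all probability measures, then one obtains precisely the Kolmogorov automorphisms within those bounds. A single model serves for one-sided and two-sided conditioning, and its alphabet is as small as in Krieger's generator theorem. Thus uniform convergence of Markov approximations, together with uniqueness, characterises the Kolmogorov property up to isomorphism, much as $\dbar$ convergence characterises the Bernoulli property.

One consequence concerns tails. By Rokhlin and Sinai \cite{RS}, the past and the future tail of every finite partition of a Kolmogorov automorphism are trivial. The two-sided tail depends on the partition: Ornstein and Weiss \cite{OW} showed that one can always find a generator whose two-sided tail is the whole $\sigma$-algebra. We show that the opposite extreme is also available for every Kolmogorov automorphism of finite entropy (Corollary \ref{cor:K}). We have not found this in the literature. Another consequence concerns smooth dynamics. The absolutely continuous invariant measure of a $C^2$ expanding circle map has a Bernoulli natural extension, and Quas \cite{Quas1,Quas2} showed that weak mixing and ergodicity may fail for $C^1$ maps. We show that $C^1$ maps realise every ergodic automorphism of finite positive entropy (Corollary \ref{cor:circle}).

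The closest earlier result is due to Kalikow \cite{Kal12}. He proved that a transformation with positive entropy and the weak Pinsker property is isomorphic to a uniform martingale over a \emph{countably infinite} alphabet. This leaves open the case of finite alphabets, which we settle; see \cite{Kal90,KKW} for earlier constructions of non-Bernoulli uniform martingales. The uniqueness criteria for $g$-measures of Walters \cite{Walters} and of Johansson, \"Oberg and Pollicott \cite{JOP} also give the Bernoulli property. Austin \cite{Austin26} has recently related the Bernoulli property of unique equilibrium measures to differentiability of the pressure. It is known that every ergodic measure on $\FS$ is the unique equilibrium measure of some continuous potential \cite{Phelps}, but this says nothing about its conditional probabilities.

We start from Austin's weak Pinsker theorem \cite{Austin}, which gives a decreasing sequence of factors, each with a Bernoulli complement in the previous one (a weak Pinsker filtration, in the terminology of \cite{Benzoni}). The $k$-th factor is recorded as a faint bias in a sparse family of coin tosses, and each family is generated from the next one. The idea of passing information down through ever weaker and longer interactions comes from the example of non-uniqueness of Bramson and Kalikow \cite{BK}. Three further ingredients are needed. For two-sided continuity we decode by sampling from a posterior distribution, which is insensitive to any single observation, as in the exponential mechanism of \cite{MT}. For uniqueness we make each level produce the correct local statistics from an arbitrary input. Finally, the resulting process does not determine the randomness used to build it. We show that the missing information is a Bernoulli factor, which can be absorbed.

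Section \ref{sec:def} collects definitions and the results we quote. In Section \ref{sec:main} we state the theorem and prepare two elementary tools. Section \ref{sec:relay} contains the inductive step and Section \ref{sec:constr} the construction. We compute the conditional probabilities and the isomorphism type in Section \ref{sec:cond}, and prove uniqueness in Section \ref{sec:uniq}. Sections \ref{sec:K} and \ref{sec:circle} give the applications, and Section \ref{sec:dbar} returns to $\dbar$-approachable shift spaces.

\section{Definitions}\label{sec:def}

\subsection{General}
The alphabet $\alf$ is a finite set containing $0$ and $1$, and $\sigma$ is the shift on $\FS$. Intervals consist of integers, and $x_I$ is the restriction of $x$ to $I$. We put $\Sg=\{-1,0,1\}$. Two probability laws are \emph{$\delta$-close} if their total variation distance is at most $\delta$.

A \emph{system} is an automorphism $T$ of a standard probability space. We identify factors with invariant $\sigma$-algebras and write $h$ for entropy. A \emph{process on} a system is a sequence $y_n=y_0\circ T^n$, and a \emph{signal} is an $\Sg$-valued process. We write $\Ber(a)$ for a Bernoulli shift of entropy $a$. It is unique up to isomorphism by Ornstein's theorem \cite{Ornstein}, and $\Ber(0)$ is a point.

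\subsection{Chains and Gibbs measures}
A \emph{transition function} is a continuous function $g(\ldots x_{-1}x_0)>0$ whose sum over $x_0$ is $1$. A probability measure $\nu$ on $\FS$ is a \emph{$g$-chain} if, for every $n$, the conditional law of $x_n$ given $(x_j)_{j<n}$ is $g(\ldots x_{n-1}\,\cdot\,)$. Invariant $g$-chains are called \emph{$g$-measures}.

A \emph{continuous specification} is a continuous function $\gamma>0$ on $\FS$ whose sum over $x_0$ is $1$. A probability measure $\nu$ is \emph{Gibbs for $\gamma$} if, for every $n$, the conditional probability of $x_n$ given $(x_j)_{j\ne n}$ is $\gamma(\sigma^nx)$. We do not require $\gamma$ to come from a translation invariant absolutely summable interaction.

We often use the following fact. Suppose that $\nu_j\to\nu$ weak$^*$, and that the conditional laws under $\nu_j$ of finitely many coordinates, given some other coordinates, are continuous and converge uniformly. Then their limit is the corresponding conditional law under $\nu$. To see this, test against continuous functions.

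\subsection{Splittings}
We write $\Y=\Y'\otimes B$ if $\Y'$ is a factor of $\Y$, the process $B$ on $\Y$ is finite-valued, i.i.d.\ and independent of $\Y'$, and together they generate $\Y$.

\begin{thm}[Austin \cite{Austin}]\label{thm:austin}
If $\Y$ is ergodic, $0<h(\Y)<\infty$ and $c>0$, then there is a splitting $\Y=\Y'\otimes B$ with $0<h(\Y')<c$.
\end{thm}

The positivity of $h(\Y')$ and the finiteness of the alphabet of $B$ are obtained from Ornstein's theorem, by moving a small Bernoulli factor into $\Y'$.

\begin{thm}[Thouvenot \cite{Thouvenot}, see also \cite{Kieffer}]\label{thm:thouvenot}
Let $\Y$ be ergodic, and let $\ZZ$ be a factor of the product of $\Y$ with a Bernoulli shift of finite or infinite entropy. If $\ZZ$ contains $\Y$ and $h(\ZZ)<\infty$, then $\ZZ\cong\Y\times\Ber(h(\ZZ)-h(\Y))$.
\end{thm}

\subsection{Kolmogorov automorphisms}
A system is \emph{Kolmogorov} if every finite-valued process on it has trivial past tail. It suffices to check this for one finite generator \cite{RS}. The \emph{two-sided tail} of a process $y$ is the intersection over $n$ of the $\sigma$-algebras generated by $(y_j)_{|j|\ge n}$.

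\begin{lem}\label{lem:K}
Let $Q$ be a finite-valued random variable on a Kolmogorov system and let $\delta>0$. For every factor $\Y'$ of sufficiently small entropy, the conditional law of $Q$ given $\Y'$ is on average $\delta$-close to the law of $Q$.
\end{lem}
\begin{proof}
We have $h(T^n,Q)\le nh(\Y')+H(Q\mid\Y')$, and triviality of the tail gives $h(T^n,Q)\to H(Q)$. Hence $H(Q)-H(Q\mid\Y')$ tends to $0$ with $h(\Y')$. Now apply Pinsker's inequality.
\end{proof}

\section{The realisation theorem}\label{sec:main}

\begin{thm}\label{thm:main}
Let $T$ be an ergodic system with $0<h(T)<\log|\alf|$. There exist an invariant measure $\mu$ on $\FS$, a transition function $g$ and a continuous specification $\gamma$ such that:
\begin{enumerate}
\item\label{main:i} $(\FS,\mu,\sigma)$ is isomorphic to $T$;
\item\label{main:ii} $\mu$ is the only $g$-measure and the only invariant Gibbs measure for $\gamma$;
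\item\label{main:iii} if $T$ is Kolmogorov, then $\mu$ is the only $g$-chain and the only Gibbs measure for $\gamma$.
\end{enumerate}
\end{thm}

The hypotheses cannot be weakened. Positivity of $g$ or $\gamma$ forces positive entropy, uniqueness forces ergodicity, and only the uniform product measure has entropy $\log|\alf|$. The converse of \eqref{main:iii} is part of Corollary \ref{cor:K}. The proof of the theorem is completed in Section \ref{sec:uniq}.

\subsection{Slots}
For $k\ge0$, a \emph{slot of level $k$} in $x\in\FS$ is an occurrence of one of the words
\[
111\,0^{k+1}\,1010\qquad\text{or}\qquad 111\,0^{k+1}\,1100 .
\]
Its \emph{sign} is $+1$ in the first case and $-1$ in the second. If it ends at $n$, its \emph{sign letters} are those at $n-2$ and $n-1$. These words end with $0$ and contain $111$ only as a prefix. Therefore
\begin{equation}\label{eq:slot}
\text{a slot containing the first letter of an occurrence of $111$ starts there.}
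\end{equation}
None of the words is a prefix of another, so distinct slots are disjoint. It follows that changing signs does not change the positions or levels of slots. It does not affect the occurrences of $111$ either, since these never contain a sign letter.

The \emph{skeleton} of $x$ is obtained by making all signs positive. Let $u^k_n(x)$ be the sign of the slot of level $k$ ending at $n$, or $0$ if there is none. The \emph{array} $u(x)=(u^k_n(x))_{k\ge0,n\in\Z}$ depends continuously on $x$, and $u^k(x)$ is its $k$-th \emph{row}.

Let $\beta$ be a positive probability vector on $\alf$; we use the same letter for its powers. Changing a sign only permutes two letters. Hence, under $\beta$, the signs are independent and fair given the skeleton. Put $p_k=\beta(u^k_0\neq0)>0$.

To \emph{write $s\in\Sg^\Z$ on level $k$ with strength $\eps$} means to redraw all signs of level $k$ as follows. We take independent uniform variables $U^k_n\in[0,1]$ and give the slot ending at $n$ the sign $+1$ if and only if $U^k_n<(1+\eps s_n)/2$.

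\subsection{Random tilings}
Fix $N\ge2$ and $C\ge2$. A \emph{tile} is an interval of length $1$ (a \emph{short} tile) or $N$ (a \emph{long} tile). A \emph{weight} $w$ assigns to every tile a number in $[1/C,C]$. For a finite interval $\Lambda$, let $Z_\Lambda(w)$ be the sum of $\prod_Iw(I)$ over all partitions of $\Lambda$ into tiles $I$, and let $P^w_\Lambda$ be the corresponding probability on these partitions.

\begin{lem}\label{lem:tiling}
Put $C'=1+NC^{N+1}$.
\begin{enumerate}[(a)]
\item If $\Lambda$ is the union of adjacent disjoint intervals $\Lambda_1,\Lambda_2$, then
$Z_{\Lambda_1}Z_{\Lambda_2}\le Z_\Lambda\le C'Z_{\Lambda_1}Z_{\Lambda_2}$.
\item As $\Lambda\uparrow\Z$, the $P^w_\Lambda$-probability of each local event converges uniformly in $w$. The limit $P^w$ is thus continuous and shift equivariant in $w$.
\item A tiling with law $P^w$ can be obtained as a measurable equivariant function of $w$ and an i.i.d.\ sequence of uniform variables.
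\end{enumerate}
\end{lem}
\begin{proof}
Call $n$ a \emph{cut} if no tile contains both $n$ and $n+1$. If $n$ is not a cut, break the tile containing it into short tiles. This operation is at most $N$-to-one, changes the weight by a factor of at most $C^{N+1}$, and adds cuts only at distance less than $N$ from $n$. This proves (a). It also shows that, given the cuts at distance at least $N$ from $n$, the point $n$ is a cut with probability at least $1/C'$.

Take independent tilings with laws $P^w_\Lambda$ and $P^w_{\Lambda'}$. Among $r$ points of $\Lambda\cap\Lambda'$ spaced $N$ apart there is a common cut with probability at least $1-(1-C'^{-2})^r$. Given the leftmost and the rightmost common cut, the two tilings have the same law between them. This proves (b).

For (c) we use coupling from the past \cite{PW}. Given that $n$ is a cut, the tilings on its two sides are independent under $P^w_\Lambda$, and hence under $P^w$. Let $q_n$ be the conditional law of the length of the next tile. Breaking that tile shows that $q_n(1)\ge1/C'$. Take a tiling with law $P^w$. Let $\ell_n$ be the length of the next tile if $n$ is a cut, and an independent sample from $q_n$ otherwise. Given $(\ell_j)_{j<n}$, the variable $\ell_n$ has law $q_n$, so the $\ell_n$ are independent.

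The cuts form a bi-infinite orbit of $n\mapsto n+\ell_n$. If $\ell_n=\dots=\ell_{n+N-1}=1$, then every such orbit passes through $n+N$. Almost surely this happens for infinitely many negative $n$, so the orbit is unique. The tiling is therefore an equivariant function of $(\ell_n)$, and we can generate each $\ell_n$ from $q_n$ and a uniform variable.
\end{proof}

The \emph{reference tiling} is the one with law $P^{1/2}$, where $1/2$ denotes the constant weight. By the renewal theorem it is the stationary renewal process in which both lengths have probability $1/2$.

\section{Relays}\label{sec:relay}

We first show that a process of small entropy can be read from a faint bias. This is Shannon's random coding argument in the stationary form of \cite{GO}.

\begin{lem}\label{lem:code}
For $k\ge1$ and $0<\eps\le1/2$ there is $c>0$ with the following property. Let $\Y$ be ergodic with $0<h(\Y)<c$, let $y$ be a finite-valued process on $\Y$, and let $\delta>0$. Then there is a signal $S$ on $\Y$ such that, if $S$ is written with strength $\eps$ on level $k$ of an independent $\beta$-sample, then $y_0$ agrees with probability at least $1-\delta$ with a function of finitely many entries of the resulting row $v$.
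\end{lem}
\begin{proof}
Put $m=k+8$, $\theta=p_k\eps/4$ and $c=\theta^2/(4m)<1/64$. Let $M$ be large. By the Shannon--McMillan theorem there is a set $\mathcal V$ of at most $e^{cM}$ words containing $y_{[0,M)}$ with probability at least $1-\delta/3$. Since $\Y$ is aperiodic, there is a Rokhlin tower of height $M$ and measure at least $1-\delta/3$ whose base is independent of $y_{[0,M)}$; see \cite{Shields}.

Choose words $\kappa(a)\in\{-1,1\}^M$ for $a\in\mathcal V$ such that
\[
\Big|\sum_{n=0}^{M-1-i}\kappa(a)_{n+i}\,\kappa(a')_n\Big|\le M/4
\qquad\text{whenever $0\le i<M$ and $(a,i)\ne(a',0)$.}
\]
For a uniformly random choice each of these sums consists of independent fair signs. So the choice fails with probability at most $2Me^{2cM-M/32}<1$.

Say that $(j,a)$ is \emph{sent} if the orbit is in the base at time $j$ and $y_{[j,j+M)}=a\in\mathcal V$. In this case put $S_{[j,j+M)}=\kappa(a)$, and put $S_n=0$ elsewhere. The sum $\sum_n\kappa(a)_nS_{j+n}$ equals $M$ if $(j,a)$ is sent. Otherwise it is at most $M/2$, because $[j,j+M)$ meets at most two sent blocks.

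Given $S$, the variable $v_n$ has mean $4\theta S_n$, and the $v_n$ in each residue class modulo $m$ are independent. By the inequalities of H\"older and Hoeffding, $\sum_n\kappa(a)_nv_{j+n}$ deviates from its mean by $\theta M$ or more with probability at most $2e^{-\theta^2M/(2m)}=2e^{-2cM}$. Comparing these sums with $3\theta M$ therefore identifies the sent pairs with $-M<j\le0$, except with probability $2Me^{-cM}<\delta/3$. Such a pair exists with probability at least $1-2\delta/3$, and it reveals $y_0$.
\end{proof}

\begin{defn}
A \emph{relay} consists of an integer $N\ge2$, a finite-valued i.i.d.\ process $B$, called the \emph{seed}, and probability vectors $K(\,\cdot\mid v,b)$ on $\Sg^N$, indexed by words $v\in\Sg^N$ and words $b$ of length $N$ over the alphabet of $B$. Given an input $v\in\Sg^\Z$, the output $s\in\Sg^\Z$ is produced as follows. Take an independent reference tiling. On each long tile $I$ draw $s_I$ independently from $K(\,\cdot\mid v_{I-N},B_I)$, and put $s=0$ on short tiles.
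\end{defn}

We make each draw using a uniform variable attached to the left end of the tile, so that the procedure is equivariant. The delay by $N$ will give one-sided continuity.

\begin{prop}\label{prop:relay}
Let $\Y$ be ergodic with $0<h(\Y)<\infty$, let $S$ be a signal on $\Y$, and let $Q$ be a finite-valued random variable on $\Y$. Fix $k,W\in\N$, $0<\eps\le1/2$ and $0<\tau<1$. There exist a splitting $\Y=\Y'\otimes B$ with $h(\Y')>0$, a signal $S'$ on $\Y'$ and a relay with seed $B$ such that:
\begin{enumerate}[(a)]
\item Changing one entry of $v$ multiplies $K(s\mid v,b)$ by at most $e^{5\eps}$.
\item Let $v$ be the row obtained by writing $S'$ with strength $\eps$ on level $k$ of a $\beta$-sample independent of $\Y$. Then the output for the input $v$ satisfies $\PP(s_0\ne S_0)\le\tau$. Moreover, $Q$ agrees with probability at least $1-\tau$ with a function of finitely many entries of $v$ and $B$.
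\item Let $v$ be any random input independent of $B$ and of the other randomness of the relay. If $v$ is stationary, or if $\Y$ is Kolmogorov, then the laws of $s_{[-W,W]}$ and $S_{[-W,W]}$ are $\tau$-close.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\eta=\tau/6$ and let $\pi$ be the law of $S_{[-W,W]}$. Call a word \emph{typical} if the empirical distribution of its subwords of length $2W+1$ is $\eta$-close to $\pi$. Choose $L\ge2W/\eta$ such that $S_{[0,L)}$ is typical with probability at least $1-\eta$, and let $\pi_L$ be the law of $S_{[0,L)}$.

Take $c$ from Lemma \ref{lem:code} and a splitting with $0<h(\Y')<c$. If $\Y$ is Kolmogorov, use Lemma \ref{lem:K} to ensure also that the conditional law of $S_{[0,L)}$ given $\Y'$ is on average $\eta^2$-close to $\pi_L$. Since $\Y'$ and $B$ generate $\Y$, there are a finite-valued process $y$ on $\Y'$, an integer $R$ and a function $f$ with
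\[
\PP\big(f(y_0,B_{[-R,R]})\ne S_0\big)\le\eta^2/L,
\]
and such that $Q$ agrees with a function of $(y_0,B_{[-R,R]})$ with probability at least $1-\eta$.

\emph{Repair.} For a word $a$ of length $L$ over the alphabet of $y$, consider the random word $z(a)=(f(a_n,B_{[n-R,n+R]}))_{0\le n<L}$. We define its repaired version $z^*(a)$.
\begin{itemize}
\item If $\Y$ is Kolmogorov, let $z^*(a)=z(a)$ when the law of $z(a)$ is $\eta$-close to $\pi_L$. For the other words $a$, let $z^*(a)$ be an independent sample from $\pi_L$.
\item If $\Y$ is not Kolmogorov, let $z^*(a)=z(a)$ when $z(a)$ is typical. Otherwise let $z^*(a)$ be a fixed typical word.
\end{itemize}
For every $a$, the subword of $z^*(a)$ of length $2W+1$ at a uniformly random position has law $\eta$-close to $\pi$. In the Kolmogorov case this holds at every position. Furthermore,
\begin{equation}\label{eq:repair}
\PP\big(z^*(y_{[0,L)})\ne S_{[0,L)}\big)\le3\eta .
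\end{equation}
Indeed, $z(y_{[0,L)})\ne S_{[0,L)}$ with probability at most $\eta^2$, which settles the second case. In the first case, the law of $z(a)$ at $a=y_{[0,L)}$ is the conditional law of $z(y_{[0,L)})$ given $\Y'$. It is on average $2\eta^2$-close to $\pi_L$, so a repair takes place with probability at most $2\eta$.

\emph{The relay.} Apply Lemma \ref{lem:code} to $\Y'$, $y$ and $\delta=\eta/L$. We get a signal $S''$ and a decoding function, which reads the entries in some interval $[-R',R']$. Choose $N\ge(2R+2R'+2L+1)/\eta$ and put $S'_n=S''_{n+N}$. We define $K(\,\cdot\mid v,b)$ by the following procedure. First draw a word $\hat y$ of length $N$ with probability proportional to
\begin{equation}\label{eq:posterior}
\EE\Big[\mathbf 1\{y_{[0,N)}=\hat y\}\prod_{n=0}^{N-1}(1+\eps S''_nv_n)\Big].
\end{equation}
Next choose a residue modulo $L$ uniformly at random. The \emph{cells} are the intervals of length $L$ that start in this residue class and lie in $[R+R',N-R-R')$. On each cell $J$ output $z^*(\hat y_J)$, computed from the letters of $b$ within distance $R$ of $J$. Output $0$ elsewhere.

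When the relay is run, a given site lies in a cell with probability at least $1-\eta$. A given interval of length $2W+1$ lies in a cell with probability at least $1-2\eta$.

Changing one entry of $v$ changes \eqref{eq:posterior}, and its sum over $\hat y$, by a factor of at most $(1+\eps)/(1-\eps)\le e^{5\eps/2}$. This proves (a).

In the setting of (b), fix the tiling and the cells. By Bayes' formula, \eqref{eq:posterior} gives the conditional law of $y_I$ given $v_{I-N}$. So $(\hat y,v_{I-N})$ and $(y_I,v_{I-N})$ have the same law. At a site $n$ of a cell, each of $\hat y_n$ and $y_n$ therefore differs from the value of the decoding function with probability at most $\delta$. Thus $\hat y=y$ on a given cell with probability at least $1-2\eta$, and \eqref{eq:repair} gives $\PP(s_0\ne S_0)\le\eta+2\eta+3\eta=\tau$. The statement about $Q$ holds with error $\eta+\delta$.

For (c), condition on $v$, the tiling, the cells and the words $\hat y$. These are jointly independent of $B$, so the content of each cell has the law of some $z^*(a)$. In the Kolmogorov case it follows that the law of $s_{[-W,W]}$ is $3\eta$-close to $\pi$. If $v$ is stationary, then so is $s$, and this law equals the average of the laws of $s_{[n-W,n+W]}$ over $1\le n\le M$. Grouping these intervals according to the cell that contains them and letting $M\to\infty$, we get the same bound.
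\end{proof}

\section{Construction of the measure}\label{sec:constr}

Let $T$ be as in Theorem \ref{thm:main}. Let $H(t)$ be the entropy of a random sign with mean $t$, and put $\Delta=H(0)-H(1/2)>0$. Take a positive probability vector of entropy $h(T)$ and move it slightly towards the uniform one. This gives $\beta$ with
\begin{equation}\label{eq:interval}
h(\beta)\in\big(h(T),\,h(T)+p_0\Delta\big).
\end{equation}
Entropy is $\dbar$-continuous, so we can fix $0<\eps_1\le1/2$ such that every invariant measure within $\dbar$ distance $\eps_1$ of $\beta$ has entropy in the same interval. By Theorem \ref{thm:austin},
\begin{equation}\label{eq:first}
T\cong\Y_1\times\Ber\big(h(T)-h(\Y_1)\big),\qquad 0<h(\Y_1)<p_0H(1/2).
\end{equation}
Fix an increasing sequence of finite partitions $\mathcal P_k$ generating the $\sigma$-algebra $\Y_1$. Level $0$ will be used to adjust the entropy by means of a parameter $\eps_0=t\in[0,1/2]$. None of the choices below depends on $t$.

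Put $S^1=0$ and $r_1=1$. Suppose that we have a factor $\Y_k$ of positive entropy, a signal $S^k$ on it, numbers $\eps_1,\ldots,\eps_k$ and $r_k$, and relays numbered $1,\ldots,k-1$. For $x\in\FS$ and $s\in\Sg^\Z$, define a random sequence $\Phi_k(x,s)$ as follows:
\begin{itemize}
\item write $s$ on level $k$ of $x$ with strength $\eps_k$;
\item for $j=k-1,\ldots,1$, give the current row $j+1$ to relay $j$, and write its output on level $j$ with strength $\eps_j$;
\item write the constant sequence $1$ on level $0$ with strength $t$.
\end{itemize}
Each step has bounded range. We can thus choose $W_k\in\N$ such that, for every value of the auxiliary randomness, the letters and the rows $0,\ldots,k$ of $\Phi_k(x,s)$ on $[-r_k,r_k]$ depend on $(x,s)$ only through $[-W_k,W_k]$. Put
\begin{equation}\label{eq:parameters}
\eps_{k+1}=\min\Big\{\frac{\eps_k}2,\frac1{k(W_k+3k)}\Big\},\qquad \tau_k=\frac{2^{-k}}{2W_k+1}.
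\end{equation}
By induction, $\Y_k$ and the seeds $B^1,\ldots,B^{k-1}$ are independent and generate $\Y_1$. So there is a finite-valued variable $Q_k$ on $\Y_k$ which, together with these seeds, determines $\mathcal P_k$ with error probability at most $2^{-k}$.

Apply Proposition \ref{prop:relay} to $\Y_k$, $S^k$ and $Q_k$, with level $k+1$ and parameters $W_k$, $\eps_{k+1}$, $\tau_k$. We obtain a splitting $\Y_k=\Y_{k+1}\otimes B^k$, a signal $S^{k+1}$ on $\Y_{k+1}$, and relay number $k$, with data $(N_k,B^k,K_k)$. Choose $r_{k+1}>r_k$ so that $[-r_{k+1},r_{k+1}]$ contains the entries used to approximate $Q_k$ in part (b). This completes the induction.

Take a $\beta$-sample $\tilde x$, the reference tilings and all the uniform variables to be independent of each other and of $\Y_1$. By Lemma \ref{lem:tiling}(c), they can be defined on the product of $\Y_1$ with a Bernoulli shift. Using them and the seeds $B^j$, put
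\[
\xi^k=\Phi_k(\tilde x,S^k).
\]

\begin{lem}\label{lem:limit}
The processes $\xi^k$ converge almost surely to a stationary process $\xi$. The factor $\Y_1$ is measurable with respect to the rows $u^j(\xi)$ and the seeds $B^j$, $j\ge1$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:relay}(b), the sequence written on level $k$ of $\xi^{k+1}$ agrees with $S^k$ on $[-W_k,W_k]$ with probability at least $1-2^{-k}$. On this event, rows $0,\ldots,k$ of $\xi^{k+1}$ and $\xi^k$ agree on $[-r_k,r_k]$. All the $\xi^k$ have the same skeleton, so they converge by the Borel--Cantelli lemma.

The same estimate shows that $u^{k+1}(\xi)=u^{k+1}(\xi^{k+1})$ on $[-r_{k+1},r_{k+1}]$ with probability at least $1-2^{-k}$. Hence $u^{k+1}(\xi)$ and $B^1,\ldots,B^k$ determine $\mathcal P_k$ with error probability at most $3\cdot2^{-k}$.
\end{proof}

Let $\mu$ be the law of $\xi$. We now show that $\mu$ can also be obtained without using the signals $S^k$. For $x\in\FS$ put $\Psi_k(x)=\Phi_k(x,s)$, where $s$ is the output of relay $k$ for the input $u^{k+1}(x)$. All the randomness in $\Psi_k$, including the seeds, is taken independent of $x$.

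\begin{lem}\label{lem:compare}
There are numbers $\theta_k\to0$ with the following property. Let $x$ be a random element of $\FS$, and assume that $x$ is stationary or $T$ is Kolmogorov. Suppose that the conditional law of $x_{[-W_k,W_k]}$ given the remaining letters is on average $\delta$-close to $\beta$. Then the laws of
\[
\big(\Psi_k(x)_{[-r_k,r_k]},B^1,\ldots,B^{k-1}\big)\quad\text{and}\quad\big(\xi^k_{[-r_k,r_k]},B^1,\ldots,B^{k-1}\big)
\]
are $(2\delta+\theta_k)$-close.
\end{lem}
\begin{proof}
Write $J=[-W_k,W_k]$. Obtain $x'$ from $x$ by replacing $x_J$ with an independent $\beta$-sample, and $x''$ by replacing $x_J$ with zeros. Let $s,s',s''$ be the outputs of relay $k$ corresponding to $x,x',x''$. The laws of $(x,s)$ and $(x',s')$ are $\delta$-close.

The arrays of $x'$ and $x''$ differ in at most $2|J|$ entries. By Proposition \ref{prop:relay}(a) and \eqref{eq:parameters}, the laws of $(x'_J,s')$ and $(x'_J,s'')$ are $\zeta$-close, where $\zeta=e^{30/k}-1$. The two components of the last pair are independent. Hence the law of $(x_J,s)$ is $2(\delta+\zeta)$-close to the product of $\beta$ and the law of $s$.

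By Proposition \ref{prop:relay}(c), the laws of $(x_J,s_J)$ and $(\tilde x_J,S^k_J)$ are therefore $(2\delta+2\zeta+\tau_k)$-close. Both pairs are independent of the randomness used by $\Phi_k$, so the claim follows from the choice of $W_k$.
\end{proof}

\section{Conditional probabilities and isomorphism}\label{sec:cond}

Let $u$ be any $\Sg$-valued array and let $j\ge1$. For a long tile $I$ of relay $j$ and a word $b$ put
\[
w_j^u(I,b)=\frac12\,\PP(B^j_I=b)\sum_{s}K_j\big(s\mid u^{j+1}_{I-N_j},b\big)\prod_{n\in I}\big(1+\eps_js_nu^j_n\big).
\]
For a short tile put $w^u_j(I,b)=\frac12\PP(B^j_I=b)$. The sums $w^u_j(I)=\sum_bw^u_j(I,b)$ form a weight in the sense of Lemma \ref{lem:tiling}, with $N=N_j$ and $C=2^{N_j+1}$. For a finite interval $\Lambda$ define
\[
F^\Lambda_0(u)=\prod_{n\in\Lambda}(1+tu^0_n),\qquad F^\Lambda_j(u)=\frac{Z_\Lambda(w^u_j)}{Z_\Lambda(1/2)},\qquad D^\Lambda_k=F^\Lambda_0F^\Lambda_1\cdots F^\Lambda_k .
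\]

Define $\Psi^\Lambda_k$ in the same way as $\Psi_k$, but use tilings with laws $P^{1/2}_\Lambda$, and write zeros outside $\Lambda$ on all the levels $0,\ldots,k$. In $\Psi^\Lambda_k(x)$, given the higher rows, row $j\le k$ has density $F^\Lambda_j$ with respect to independent fair signs. So the signs of levels $0,\ldots,k$ have joint density $D^\Lambda_k$. By Lemma \ref{lem:tiling}(b), $\Psi^\Lambda_k(x)$ converges in law to $\Psi_k(x)$ as $\Lambda\uparrow\Z$, jointly with the seeds.

In particular, $\Psi^\Lambda_k(\tilde x)$ has law $\mu^\Lambda_k=D^\Lambda_k(u(\cdot))\,\beta$. Lemma \ref{lem:compare} with $\delta=0$ gives
\begin{equation}\label{eq:weak}
\mu=\lim_{k\to\infty}\lim_{\Lambda\uparrow\Z}\mu^\Lambda_k,
\end{equation}
and this convergence holds jointly with any finite number of seeds.

\begin{lem}\label{lem:ratio}
Fix $l$, and consider the pairs of arrays $u,u'$ whose $j$-th rows agree outside $[-l-j,l+j]$ for every $j$. On this compact set the limits
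\[
\rho_k(u',u)=\lim_{\Lambda\uparrow\Z}\frac{D^\Lambda_k(u')}{D^\Lambda_k(u)},\qquad\rho(u',u)=\lim_{k\to\infty}\rho_k(u',u)
\]
are uniform, continuous and positive. The quotient $\rho/\rho_k$ depends only on the rows above $k$. If these rows of $u$ and $u'$ differ in $m$ entries, then $|\log(\rho/\rho_k)|\le8m\eps_{k+1}$.
\end{lem}
\begin{proof}
For $j\ge1$, the ratio $F^\Lambda_j(u')/F^\Lambda_j(u)$ is the $P^{w^u_j}_\Lambda$-expectation of $\prod_Iw^{u'}_j(I)/w^u_j(I)$. This is a bounded function of the tiles in a fixed window, so the ratio converges uniformly by Lemma \ref{lem:tiling}(b). For $j=0$ the ratio is eventually constant.

In a given tiling, each entry of the array affects the weight of at most one tile. Changing $u^j_n$ thus changes $F^\Lambda_j$ by a factor of at most $e^{3\eps_j}$. By Proposition \ref{prop:relay}(a) it changes $F^\Lambda_{j-1}$ by a factor of at most $e^{5\eps_j}$, and it changes no other factor. Since $\sum_jj\eps_j<\infty$, all the assertions follow.
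\end{proof}

\begin{prop}\label{prop:gibbs}
The measure $\mu$ is Gibbs for a continuous specification $\gamma$, and is a $g$-measure for a transition function $g$.
\end{prop}
\begin{proof}
Let $x^a$ be $x$ with $x_0$ replaced by $a$. Lemma \ref{lem:ratio} applies to $u(x^a)$ and $u(x)$ with $l=8$. So the two-sided conditional probabilities of $\mu^\Lambda_k$ converge uniformly to
\[
\gamma(x)=\beta(x_0)\Big/\sum_{a\in\alf}\beta(a)\,\rho\big(u(x^a),u(x)\big).
\]
By \eqref{eq:weak} and invariance, $\mu$ is Gibbs for $\gamma$.

Let $u_{\le n}$ denote $u$ with the entries at times greater than $n$ replaced by $0$. Suppose that a slot of level $j$ ends at $n$. Then $F^\Lambda_j(u_{\le n})$ is an affine function of $u^j_n$. The factor $F^\Lambda_{j-1}(u_{\le n})$ does not depend on $u^j_n$: because of the delay, a tile reading this entry lies to the right of $n$, and so has weight $1/2$. Hence the average of $D^\Lambda_k(u_{\le n})$ over the sign of this slot is $D^\Lambda_k(u_{\le n-1})$.

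It follows that the $\beta$-expectation of $D^\Lambda_k(u)$ given the skeleton and $u_{\le2}$ is $D^\Lambda_k(u_{\le2})$. The skeleton and $u_{\le2}$ determine $(x_n)_{n\le0}$, while $u_{\le2}$ is determined by $(x_n)_{n\le2}$. Under $\mu^\Lambda_k$, the conditional probability of $x_0$ given the past is therefore proportional to
\[
\sum_{x_1,x_2}\beta(x_0)\beta(x_1)\beta(x_2)\,\frac{D^\Lambda_k(u_{\le2}(x))}{D^\Lambda_k(u_{\le-1}(x))}.
\]
By Lemma \ref{lem:ratio}, these expressions converge uniformly to a continuous positive function. Normalising it gives $g$.
\end{proof}

\begin{prop}\label{prop:iso}
For some $t\in[0,1/2]$, the system $(\FS,\mu,\sigma)$ is isomorphic to $T$.
\end{prop}
\begin{proof}
Let $\xi^\circ$ be $\xi$ with all signs of level $0$ made positive. It does not depend on $t$. Let $\X$ be the factor generated by $\xi^\circ$, and let $\ZZ$ be generated by $\X$ and all the seeds. By Lemma \ref{lem:limit}, $\ZZ=\X\vee\Y_1$. These systems are ergodic and have finite entropy, and Theorem \ref{thm:thouvenot} gives
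\begin{equation}\label{eq:isoY}
\ZZ\cong\Y_1\times\Ber(a)\qquad\text{for some }a\ge0.
\end{equation}

Next we find the conditional law of the seeds given $\xi$. Given $\Psi^\Lambda_k(\tilde x)=x$, with $u=u(x)$, Bayes' formula shows that the tilings and seeds of different relays are independent. The $j$-th tiling has law $P^{w^u_j}_\Lambda$. Given this tiling, the words $B^j_I$ are independent, with laws proportional to $w^u_j(I,\cdot)$. By Lemma \ref{lem:tiling}(b), the conditional probabilities of cylinder events for the seeds converge uniformly as $\Lambda\uparrow\Z$ to continuous functions of $x$ that do not depend on $k$.

By the joint form of \eqref{eq:weak}, the same description, with $P^{w^u_j}$ in place of $P^{w^u_j}_\Lambda$, gives the law of the seeds conditioned on $\xi$. This description does not involve row $0$. By Lemma \ref{lem:tiling}(c), the seeds can thus be generated equivariantly from $\xi^\circ$ and an independent i.i.d.\ process. A second application of Theorem \ref{thm:thouvenot} yields
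\begin{equation}\label{eq:isoX}
\ZZ\cong\X\times\Ber(b),\qquad b=h(\ZZ)-h(\X)\le h(\Y_1).
\end{equation}

Finally, $\xi$ is obtained from $\xi^\circ$ by choosing independent signs with mean $t$ at a set of sites of density $p_0$. So Theorem \ref{thm:thouvenot} gives $(\FS,\mu,\sigma)\cong\X\times\Ber(p_0H(t))$. By \eqref{eq:first} we have $p_0H(t)>b$. Using \eqref{eq:isoX} and \eqref{eq:isoY} we conclude that
\[
(\FS,\mu,\sigma)\cong\ZZ\times\Ber(p_0H(t)-b)\cong\Y_1\times\Ber\big(h(\mu)-h(\Y_1)\big).
\]

In view of \eqref{eq:first}, it remains to make $h(\mu)=h(\X)+p_0H(t)$ equal to $h(T)$. For $t=0$, a sign of $\xi$ can differ from the fair sign given by its uniform variable $U^j_n$ only if $|U^j_n-1/2|\le\eps_1/2$. Thus $\mu$ is within $\dbar$ distance $\eps_1$ of $\beta$, and $h(\mu)$ lies in the interval \eqref{eq:interval}. As $t$ increases to $1/2$, the entropy decreases continuously by $p_0\Delta$, so it takes the value $h(T)$.
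\end{proof}

\section{Uniqueness}\label{sec:uniq}

Let $\nu$ be any Gibbs measure for $\gamma$. Positive single-site conditional probabilities determine those of finite sets. Hence, if $x$ and $x'$ agree outside a finite set, then the ratio of their conditional probabilities under $\nu$, given the letters outside this set, is
\begin{equation}\label{eq:cocycle}
\rho\big(u(x'),u(x)\big)\prod_n\beta(x'_n)/\beta(x_n).
\end{equation}
We will show that $\nu$ is nearly of the form considered in Lemma \ref{lem:compare}.

Fix $k$, and call a slot \emph{low} if its level is at most $k$. Let $V$ be a finite interval, and let $E_V$ be the event that $111$ occurs immediately before and immediately after $V$. On $E_V$, by \eqref{eq:slot}, a slot meeting $V$ ends in $V$ and starts at most three sites before $V$. Such slots are therefore determined by $x_V$, and their sign letters lie in $V$.

Partition $E_V$ into \emph{classes}, two sequences being in the same class if they differ only in $V$ and in the signs of low slots disjoint from $V$. This partition is measurable. Each class $\mathcal C$ is a product space, whose coordinates are $x_V$ and these signs.

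On $\mathcal C$, the rows above $k$ depend only on $x_V$. By Lemma \ref{lem:ratio}, $\rho/\rho_k$ has the form $R(x'_V)/R(x_V)$ on $\mathcal C$. Here $R$ is a positive function that is unaffected by changes of low signs, and
\begin{equation}\label{eq:R}
\max R/\min R\le\exp(16|V|\eps_{k+1}).
\end{equation}
Let $\lambda_{\mathcal C}$ be the probability on $\mathcal C$ under which $x_V$ has law proportional to $\beta R$, and the other coordinates are independent fair signs.

\begin{lem}\label{lem:class}
For $\nu$-almost every class $\mathcal C$, the conditional measure $\nu_{\mathcal C}$ is the law of $\Psi_k(x)$, where $x$ has law $\lambda_{\mathcal C}$.
\end{lem}
\begin{proof}
Call a probability on $\mathcal C$ \emph{admissible} if the conditional law of each finite set of coordinates, given the others, is described by the ratios \eqref{eq:cocycle}. Almost every $\nu_{\mathcal C}$ is admissible.

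Under $\lambda_{\mathcal C}$, all the low signs are independent and fair given the skeleton and the other signs. Redrawing them preserves $\mathcal C$. So $\Psi^\Lambda_k(x)$ has density $D^\Lambda_k$ with respect to $\lambda_{\mathcal C}$. Letting $\Lambda\uparrow\Z$ and using Lemma \ref{lem:ratio}, we see that the law of $\Psi_k(x)$ is admissible.

It remains to show that there is only one admissible measure, which we do by the classical one-dimensional argument (compare \cite[Section 8.3]{Georgii}). Let $V\subseteq\Lambda_0\subseteq\Lambda$ be intervals, and let $\Lambda_\pm$ be the two components of $\Lambda\setminus\Lambda_0$. By Lemma \ref{lem:tiling}(a), $D^\Lambda_k$ equals $D^{\Lambda_-}_kD^{\Lambda_0}_kD^{\Lambda_+}_k$ up to a factor bounded in terms of $k$. Each of these three functions reads a bounded number of entries outside its own interval. Replacing those entries by $0$ costs another bounded factor.

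Consider the coordinates of $\mathcal C$ given by $x_V$ and by the slots ending in $\Lambda_0$. By the preceding paragraph, their conditional laws for any two values of the remaining coordinates are comparable, with a constant independent of $\Lambda_0$. Hence there is $c\in(0,1)$ such that $\nu_1\ge c\nu_2$ for all admissible $\nu_1,\nu_2$. The measure $(\nu_1-c\nu_2)/(1-c)$ is then admissible as well. Iterating gives $\nu_1\ge(1-(1-c)^n)\nu_2$ for all $n$, so $\nu_1=\nu_2$.
\end{proof}

\begin{prop}\label{prop:unique}
If $\nu$ is invariant, or if $T$ is Kolmogorov, then $\nu=\mu$.
\end{prop}
\begin{proof}
Let $G_k$ be the event that $111$ occurs both in $[-W_k-3k,-W_k)$ and in $(W_k,W_k+3k]$. We have
\[
1-\nu(G_k)\le2\big(1-(\min\gamma)^3\big)^k\longrightarrow0 .
\]
On $G_k$, let $V$ be the interval between the leftmost occurrence in the first of these intervals and the rightmost occurrence in the second. It contains $[-W_k,W_k]$, and $|V|\eps_{k+1}\le3/k$ by \eqref{eq:parameters}. The event that $V$ takes a given value is a union of the corresponding classes.

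Take a sample from $\nu$ and replace its low signs with independent fair ones. Call the result $x$. It is stationary if $\nu$ is invariant. By Lemma \ref{lem:class}, on $G_k$ and given the class $\mathcal C$, the sequence $x$ has law $\lambda_{\mathcal C}$ and $\Psi_k(x)$ has law $\nu_{\mathcal C}$. So the law of $\Psi_k(x)$ is $(1-\nu(G_k))$-close to $\nu$.

By \eqref{eq:R}, the sequence $x$ satisfies the hypothesis of Lemma \ref{lem:compare} with $\delta=(1-\nu(G_k))+(e^{48/k}-1)$. Thus the total variation distance on $[-r_k,r_k]$ between $\nu$ and the law of $\xi^k$ tends to $0$. Lemma \ref{lem:limit} now gives $\nu=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:gibbs}, \ref{prop:iso} and \ref{prop:unique}, it is enough to check that every $g$-chain is Gibbs for $\gamma$. Fix $m\in\Z$ and a past $z=(z_n)_{n<m}$. Let $\nu_z$ be the law of the sequence that equals $z$ before time $m$ and is then generated by $g$.

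The measure $\mu$ has full support and $g$ is continuous. So $\nu_z$ is the weak$^*$ limit, as $M\to\infty$, of $\mu$ conditioned on $x_{[-M,m)}=z_{[-M,m)}$. Each of these measures has conditional probabilities $\gamma$ at all sites $n\ge m$, and hence so does $\nu_z$. For every $m$, a $g$-chain is a mixture of the measures $\nu_z$. It is therefore Gibbs for $\gamma$.
\end{proof}

\section{Kolmogorov automorphisms and Markov approximations}\label{sec:K}

\begin{cor}\label{cor:K}
For an ergodic system $T$ with $0<h(T)<\log|\alf|$, the following are equivalent:
\begin{enumerate}
\item\label{K:i} $T$ is Kolmogorov;
\item\label{K:ii} $T$ is isomorphic to the only Gibbs measure of a continuous specification on $\FS$;
\item\label{K:iii} $T$ is isomorphic to the only $g$-chain of a transition function over $\alf$;
\item\label{K:iv} $T$ has an $\alf$-valued generating process with trivial two-sided tail.
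\end{enumerate}
\end{cor}
\begin{proof}
By Theorem \ref{thm:main}, \eqref{K:i} implies \eqref{K:ii} and \eqref{K:iii}. Conditioning a Gibbs measure on an event of the two-sided tail gives a Gibbs measure, so \eqref{K:ii} implies \eqref{K:iv}. Similarly, conditioning a $g$-chain on an event of the past tail gives a $g$-chain. Thus each of \eqref{K:iii} and \eqref{K:iv} provides a finite generator with trivial past tail, which implies \eqref{K:i}.
\end{proof}

\begin{cor}\label{cor:markov}
Every ergodic system with $0<h(T)<\log|\alf|$ is isomorphic to a measure $\mu$ on $\FS$ for which $\mu(x_0\mid x_{-n}\ldots x_{-1})$ converges uniformly to a positive limit. Moreover, any stationary Markov chains $\nu_n$ whose transition probabilities converge uniformly to that limit satisfy $\nu_n\to\mu$ and $h(\nu_n)\to h(\mu)$.
\end{cor}
\begin{proof}
Take $\mu$ and $g$ from Theorem \ref{thm:main}. The conditional probabilities in question are averages of $g$ over cylinders, so they converge uniformly to $g$. Every limit point of $(\nu_n)$ is a $g$-measure, hence equals $\mu$. If $g_n$ is the transition probability of $\nu_n$, then $h(\nu_n)=-\int\log g_n\,d\nu_n\to-\int\log g\,d\mu=h(\mu)$.
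\end{proof}

Since the Bernoulli processes form a $\dbar$-closed class \cite{Ornstein}, none of these sequences converges in $\dbar$ unless $T$ is Bernoulli.

\section{Expanding maps}\label{sec:circle}

The next proof follows Bowen's construction of a horseshoe of positive measure \cite{Bowen}. The link between $g$-measures and $C^1$ expanding maps is the one exploited in \cite{Quas1,Quas2}.

\begin{cor}\label{cor:circle}
Let $d\ge2$ be an integer and let $T$ be ergodic with $0<h(T)<\log d$. There are a $C^1$ expanding circle map $f$ of degree $d+1$ and a Cantor set $\Sigma$ of positive length such that normalised length on $\Sigma$ is $f$-invariant and has natural extension isomorphic to $T$.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:main} to $T^{-1}$ and $\alf=\{0,\ldots,d-1\}$. Let $m$ be the law under $\mu$ of $(x_0,x_{-1},\ldots)\in\Sigma=\alf^{\N}$. The one-sided shift on $(\Sigma,m)$ has Jacobian $1/g$ and natural extension $T$.

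Order $\Sigma$ lexicographically and measure lengths in it by $m$. For each word $w$ of length $n\ge0$ and each $a<d-1$, insert an arc $J(w,a)$ of length $m[w]/(n+2)^2$ between the cylinders $[wa]$ and $[w(a+1)]$. Join the largest point to the smallest by an arc $J_*$ of length $1$. We obtain a circle of finite length $\ell$ containing $\Sigma$ as a Cantor set.

Put $\varphi=1/g$ on $\Sigma$. Extend $\varphi$ continuously over each closed inserted arc, keeping $\varphi>1$, so that its integral is $\ell+1$ over $J_*$, is $1$ over $J(\emptyset,a)$, and is the length of $J(w,a)$ over $J(bw,a)$ for each letter $b$. The required mean values exceed $1$. On $J(bw,a)$, with $|w|=n$, the mean value is
\[
\Big(\frac{n+3}{n+2}\Big)^2\frac{m[w]}{m[bw]},
\]
which is uniformly close to the values of $1/g$ on $[bw]$ when $n$ is large. So we can make the oscillation of $\varphi$ on these arcs tend to $0$, and then $\varphi$ is continuous on the circle.

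The total integral of $\varphi$ is $(d+1)\ell$. Let $f$ be the circle map with derivative $\varphi$ that fixes the smallest point of $\Sigma$. Adding up the prescribed integrals shows that $f$ coincides with the shift on $\Sigma$.
\end{proof}

\section{$\dbar$-approachable shift spaces}\label{sec:dbar}

It was noted in \cite{KKK} that a $\dbar$-approachable shift space may have several measures of maximal entropy. We close by observing that, as in Theorem \ref{thm:main}\eqref{main:ii}, uniqueness does not restrict the isomorphism type. This is much easier, because words may now be forbidden, and the construction is in the spirit of \cite{KOR,Pavlov}.

By \cite[Theorem 6]{KKK}, a one-sided shift space $X$ with $\sigma(X)=X$ is chain mixing and $\dbar$-approachable if it has the \emph{$\dbar$-shadowing property}. This means that, for each $\eps>0$, every infinite concatenation of sufficiently long words of $X$ differs from some point of $X$ on a set of upper density less than $\eps$.

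\begin{prop}
Every ergodic system of finite positive entropy $h$ is the natural extension of the unique measure of maximal entropy of a chain mixing $\dbar$-approachable shift space.
\end{prop}
\begin{proof}
Let $Y$ be a uniquely ergodic shift space modelling the system \cite{Krieger}, and let $c_n$ be the number of its words of length $n$. Since $\log c_n=hn+o(n)$, there is a nondecreasing function $f\colon\N\to\N$ with $f(n)=o(n)$ and
\[
q=\sum_{n\ge1}\sum_{j\ge f(n)}c_ne^{-h(n+j)}<1 .
\]
Add a new letter $*$. Define $X$ by forbidding the $*$-free words that do not appear in $Y$, and the words $w*^ja$ with $w$ nonempty and $*$-free, $1\le j<f(|w|)$ and $a\ne*$. Any point of $X$ can be preceded by $*$, so $\sigma(X)=X$. In a concatenation of long words of $X$, overwrite the last $f(n)$ letters of each word of length $n$ with stars. The result lies in $X$, which proves $\dbar$-shadowing.

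Let $\nu$ be an ergodic measure on $X$ with $0<\nu[*]<1$. Almost every point eventually splits into blocks $w*^j$ with $j\ge f(|w|)$. If $\bar\ell$ is their mean length, then the entropy of one block is at most $h\bar\ell+\log q$. Abramov's formula gives $h(\nu)<h$. The only other ergodic measures are the point mass at $*^\infty$ and the measure on $Y$.
\end{proof}

\end{document}
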